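\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\p}{\mathrm{p}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}
\newtheorem{lem}[teor]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\title[The Calabi-Yau problem in HKT geometry]{The Calabi-Yau problem in HKT geometry: a solution in dimension eight and a counterexample on Hopf manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the parabolic quaternionic Monge-Amp\`ere equation has a convergent long-time solution on every compact HKT manifold of real dimension $8$ with holomorphically trivial canonical bundle. This settles the conjecture of Alesker and Verbitsky in that dimension. In arbitrary dimension we obtain convergence under a condition on the Obata connection which holds on hyperk\"ahler manifolds, on locally conformally hyperk\"ahler manifolds and on HKT nilmanifolds. Without the assumption on the canonical bundle the conjecture is false: in each dimension $4n\geq 8$ we find a locally flat HKT Hopf manifold and a smooth datum for which the flow has a finite-time singularity and the elliptic equation has no $C^2$ solution.
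\end{abstract}

\maketitle

\section{Introduction}
A {\em hypercomplex manifold} is a manifold $M$ of real dimension $4n$, always connected in this paper, carrying complex structures $I,J,K$ with $IJ=-JI=K$. Exactly one torsion-free connection $\nabla$, the {\em Obata connection}, preserves all three. A metric $g$ which is Hermitian for $I,J,K$ is {\em hyperhermitian}, and it is encoded in the $(2,0)$-form
$$
\Omega(Z,W)=2g(JZ,W)\,,\qquad Z,W\in T^{1,0}_IM\,.
$$
One says that $g$ is {\em HKT} when $\partial\Omega=0$. We put $\partial_J=J^{-1}\bar\partial J$, where $J\alpha=\alpha(J\cdot,\dots,J\cdot)$, and $\Omega_\varphi=\Omega+\partial\partial_J\varphi$. The notation $\Omega_\varphi>0$ means that $\Omega_\varphi$ is the form of a hyperhermitian metric $g_\varphi$.

For compact $M$ and $F\in C^\infty(M)$, the {\em quaternionic Monge-Amp\`ere equation} asks for a function $\varphi$ and a constant $b>0$ such that
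\begin{equation}\label{MA}
\Omega_\varphi^n=b\,{\rm e}^F\,\Omega^n\,,\qquad \Omega_\varphi>0\,.
\end{equation}
Alesker and Verbitsky \cite{AV10} conjectured that a smooth solution exists whenever $g$ is HKT and the canonical bundle of $(M,I)$ is holomorphically trivial. The same question has since been asked on all compact HKT, or even hyperhermitian, manifolds (see \cite{AS17,DS,GV26}).

For $n=1$ the equation is linear. For $n\geq2$ the $C^0$ estimate is known \cite{AS17,AV10,Sroka}, but smooth solutions for arbitrary $F$ have been obtained only in the presence of a compatible metric which is flat hyperk\"ahler (Alesker \cite{Alesker}), hyperk\"ahler (Dinew and Sroka \cite{DS}) or locally conformally hyperk\"ahler (Gentili and Vezzoni \cite{GV26}). Torus-invariant data on $8$-dimensional nilmanifolds are treated in \cite{GV22}. Gentili, Trusiani and Vezzoni \cite{GTV} construct continuous weak solutions on locally flat HKT manifolds with trivial canonical bundle.

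Bedulli, Gentili and Vezzoni \cite{BGV} studied \eqref{MA} through the flow
\begin{equation}\label{flow}
\varphi_t=\log\frac{\Omega_\varphi^n}{\Omega^n}-F\,,\qquad \Omega_\varphi>0\,,\qquad \varphi(\cdot,0)=0\,.
\end{equation}
Fix a smooth probability measure $\mu$ and set $\tilde\varphi=\varphi-\int_M\varphi\,d\mu$. We say that {\em the flow converges} if $\varphi$ exists and is smooth for all $t\geq0$, and $\tilde\varphi$ tends in $C^\infty$-topology to a function which solves \eqref{MA} for some $b$. The main theorem of \cite{BGV} gives convergence when $(I,J,K)$ is locally flat and admits a hyperk\"ahler metric. Flatness was removed in \cite{BGV2}.

Our first result needs neither assumption.

\begin{teor}\label{eight}
Let $(M,I,J,K,g)$ be a compact HKT manifold of real dimension $8$ such that the canonical bundle of $(M,I)$ is holomorphically trivial. Then the flow \eqref{flow} converges for every $F\in C^\infty(M)$. In particular, the Alesker-Verbitsky conjecture holds in real dimension $8$.
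\end{teor}

We deduce it from a criterion valid in all dimensions. For $X\in T_xM$ let $\tilde X$ be the local vector field obtained by parallel transport along the Obata geodesics issuing from $x$. Given $r>0$, consider the following condition.

\medskip\noindent
$(\mathrm S_r)$\quad {\em For every $\epsilon>0$ there is a continuous function $N\colon TM\setminus0\to(0,\infty)$, positively homogeneous of degree one, such that for all $x\in M$ and $0\neq X\in T_xM$ the function $N(\tilde X)$ is $C^2$ near $x$ and}
$$
\partial\partial_J\big(N(\tilde X)^r\big)\leq\epsilon\,N(X)^r\,\Omega\qquad\mbox{\em at }x\,.
$$

On a compact manifold this depends only on $(I,J,K)$. We call $\nabla$ {\em distal} if there are parallel subbundles $0=E_0\subset\dots\subset E_l=TM$ such that each $E_i/E_{i-1}$ has a parallel positive definite metric.

\begin{teor}\label{criterion}
Let $(M,I,J,K,g)$ be a compact hyperhermitian manifold satisfying $(\mathrm S_r)$ for some $r>1$. Then the flow \eqref{flow} converges for every $F\in C^\infty(M)$. The hypothesis holds if $(I,J,K)$ admits a locally conformally hyperk\"ahler metric, and it holds if $\nabla$ is distal. The latter is the case on hyperk\"ahler manifolds and on all nilmanifolds with an invariant hypercomplex structure admitting an HKT metric.
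\end{teor}

Some hypothesis is necessary. For $n\geq2$ and real $k\geq1$ write $\H^n=\H\times\H^{n-1}$ and consider the locally flat Hopf manifold
$$
M_{n,k}=(\H^n\setminus\{0\})\big/\big((q,y)\sim(2q,2^ky)\big)\cong S^1\times S^{4n-1}\,.
$$

\begin{teor}\label{counter}
The manifold $M_{n,k}$ carries an HKT metric $g$ with the following properties.
\begin{enumerate}
\item If $k<2$, the flow \eqref{flow} converges for every $F$.
\item If $k>2+\frac1{n-1}$, then for every $t_0>0$ there is $F\in C^\infty(M_{n,k})$ such that \eqref{flow} has no smooth solution on $[0,t_0]$ and \eqref{MA} has no $C^2$ solution, for any $b$.
\end{enumerate}
\end{teor}

Thus the triviality of the canonical bundle cannot be dropped from Theorem \ref{eight}, nor can the hyperk\"ahler metric be simply dropped from the theorem of \cite{BGV}. We shall see that $M_{n,k}$ satisfies $(\mathrm S_{2/k})$. Taking $n$ large shows that the threshold in Theorem \ref{criterion} is optimal: no $r<1$ suffices in all dimensions. We do not settle the conjecture with trivial canonical bundle in real dimension $12$ or more, beyond the cases covered by Theorem \ref{criterion}.

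\medskip
The argument is arranged as follows.
\begin{enumerate}
\item[Step 1.] The Obata curvature drops out of the commutation formulas for the quaternionic Hessian (Lemma \ref{commute}). On hyperk\"ahler manifolds such cancellations go back to \cite{DS}, see also \cite{GV25}.

\vspace{0.1cm}
\item[Step 2.] Condition $(\mathrm S_r)$ gives a second order estimate (Lemma \ref{second}), and Theorem \ref{criterion} follows. The closest earlier estimate is that of \cite{GV26}, which also combines a logarithmic weight with an inequality of Alesker. We work on $TM$ instead of taking a trace.

\vspace{0.1cm}
\item[Step 3.] Under the assumptions of Theorem \ref{eight} the Obata connection is distal (Lemma \ref{parallel}). Here we use that hyperhermitian metrics of fixed volume on $\H^2$ form a real hyperbolic space, and we adapt the Bochner technique of Siu and Sampson \cite{Sampson,Siu}.

\vspace{0.1cm}
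\item[Step 4.] On $M_{n,k}$ an explicit barrier prevents the volume form of a symmetric $C^2$ potential of bounded oscillation from being small on a certain cone (Lemma \ref{barrier}). This yields Theorem \ref{counter}.
\end{enumerate}

\begin{rem}
An HKT metric on a compact manifold is balanced if $\Omega^n$ is holomorphic \cite{V09}. So in the setting of Theorem \ref{eight} every HKT form $\Omega$ can be deformed to a balanced one $\Omega_\varphi$. Step 3 also shows that no compact HKT manifold has Obata holonomy equal to ${\rm SL}(2,\H)$.
\end{rem}

\section{Preliminaries}
Sums over $L$ run over $\{1,I,J,K\}$. For a real bilinear form $B$ on a tangent space put
$$
\p(B)=\frac14\sum_LB(L\cdot,L\cdot)\,,\qquad \Phi(B)(Z,W)=B(W,JZ)-B(Z,JW)\,,
$$
where $Z,W\in T^{1,0}_IM$. Let $V$ be the bundle of symmetric forms with $\p(B)=B$. Then $\Phi(g)=\Omega$, and $\Phi$ identifies $V$ with the {\em q-real} $(2,0)$-forms, those with $J\alpha=\bar\alpha$. From the definition,
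$$
\Phi(B(I\cdot,I\cdot))=\Phi(B)\,,\qquad \Phi(B(J\cdot,J\cdot))=\Phi(B^t)=\overline{J\Phi(B)}\,.
$$
Hence $\Phi(B)=\Phi(\p(B))$ if $B$ is symmetric. If $B$ is skew, then $i\Phi(B)$ is q-real, and it vanishes when $B$ is $J$-invariant. As $\nabla$ is torsion-free, every $1$-form $\alpha$ satisfies
\begin{equation}\label{exact}
\Phi(\nabla\alpha)=-\partial\big((J\alpha)^{1,0}\big)\,.
\end{equation}
Taking $\alpha=d\varphi$ gives the first of the formulas (cf.\ \cite{AV06})
$$
g_\varphi=g+\p(\nabla^2\varphi)\,,\qquad \frac{\Omega_\varphi^n}{\Omega^n}=\Big(\frac{\det g_\varphi}{\det g}\Big)^{1/4}\,.
$$
The second follows by simultaneous diagonalization. All determinants and traces are real ones. We shall also use that $0\leq\p(\alpha\otimes\alpha)\leq\frac14|\alpha|_g^2\,g$.

We recall from \cite{Sol} that the curvature $R$ of $\nabla$ satisfies $R(LX,LY)=R(X,Y)$, and that
\begin{equation}\label{obata}
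\nabla_XY=\tfrac12\big([X,Y]+I[IX,Y]-J[X,JY]+K[IX,JY]\big)\,.
\end{equation}

\begin{lem}\label{commute}
Let $\varphi$ be a smooth function on a hypercomplex manifold and $H=\p(\nabla^2\varphi)$. For all tangent vectors $X,Y$,
\begin{align}
(\nabla_YH)(X,X)&=\sum_L(\nabla_{LX}H)(LX,Y)\,,\label{third}\\
\sum_L(\nabla^2_{LY,LY}H)(X,X)&=\sum_L(\nabla^2_{LX,LX}H)(Y,Y)\,.\label{fourth}
\end{align}
\end{lem}
\begin{proof}
Let $SY=R(Y,X)X$. The Bianchi identity for $(Y,IX,X)$ reads $SI+IS=-R(X,IX)$, so $J(SI+IS)=(SI+IS)J$. Multiplying on the left by $K$ gives $S-ISI-JSJ-KSK=0$, that is,
\begin{equation}\label{curv}
\sum_LR(Y,LX)LX=0\,.
\end{equation}
Put $A=\sum_LLY\otimes LY$ and $B=\sum_LLX\otimes LX$, and write $\varphi_{abc}=\nabla_a\nabla_b\nabla_c\varphi$, and so on. By \eqref{curv},
\begin{equation}\label{swap}
B^{cd}\varphi_{bcd}=B^{cd}\varphi_{cdb}\,.
\end{equation}
Tensors of the form $B$ span a parallel subbundle, so \eqref{swap} may be differentiated. Therefore
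$$
A^{ab}B^{cd}\varphi_{abcd}=A^{ab}B^{cd}\varphi_{acdb}=A^{ab}B^{cd}\varphi_{cabd}=A^{ab}B^{cd}\varphi_{cdab}\,.
$$
In the middle step the exchange of $a$ and $c$ produces two curvature terms. By \eqref{curv}, one is killed by $B$ and the other by $A$. This proves \eqref{fourth}.

The right-hand side of \eqref{third} is $\frac14\sum_{L,L'}\nabla^3\varphi(LX,L'LX,L'Y)$. By \eqref{swap} the terms with $L'=1$ give the left-hand side. Those with $L'=I$ add up to $-\frac14d\varphi\big((R(X,IX)+R(JX,KX))IY\big)$, which is zero because $R(JX,KX)=-R(X,IX)$. The cases $L'=J,K$ follow by cyclic permutation.
\end{proof}

The next inequality is a version, for a single direction, of \cite[Proposition 3.1]{Alesker} and of its extension in \cite{GV26}.

\begin{lem}\label{half}
Let $h$ be a hyperhermitian metric, $X\ne0$, and $\alpha=\sum_L(\nabla_{LX}h)(LX,\cdot)$. Then
$$
|\alpha|_h^2\leq\frac12\,h(X,X)\sum_L|\nabla_{LX}h|_h^2\,.
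$$
\end{lem}
\begin{proof}
We may assume $h(X,X)=1$. Let $S_L=\nabla_{LX}h\in V$, let $a_L=S_L(X,X)$, and let $c_L$ be the norm of the restriction of $S_L(X,\cdot)$ to $(\H X)^\perp$. Invariance under $I,J,K$ gives $|S_L|_h^2\geq4a_L^2+8c_L^2$ and $\alpha(LX)=a_L$. Thus
$|\alpha|_h^2\leq\sum a_L^2+(\sum c_L)^2\leq\sum(a_L^2+4c_L^2)$.
\end{proof}

We need the known $C^0$ estimate \cite{AS17,Sroka} with a constant depending only on an upper bound for the volume form. We include the proof, which follows B\l ocki \cite{Blocki} and Sz\'ekelyhidi \cite{Sz}.

\begin{lem}\label{C0}
Let $(M,I,J,K,g)$ be compact hyperhermitian. If $\varphi\in C^2(M)$, $\Omega_\varphi>0$ and $\Omega^n_\varphi\leq\Lambda\Omega^n$, then $\osc\varphi\leq C$, where $C$ depends only on $(M,I,J,K,g)$ and $\Lambda$.
\end{lem}
\begin{proof}
Assume $\max\varphi=0$. Since $\tr_g\nabla^2\varphi\geq-4n$, the weak Harnack inequality \cite[Theorem 9.22]{GT} on a chain of balls gives $\int_M|\varphi|^{p_0}\leq C$ for some $p_0>0$.

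Take a coordinate unit ball, with uniform bounds on the data, centred at a minimum point of $\varphi$, and set $v=\varphi+\epsilon|x|^2$. Let $P$ be the set where $|Dv|<\epsilon$, $D^2v\geq0$ and $\varphi\leq\min\varphi+\epsilon$. For $|\xi|<\epsilon$ the function $v-\xi\cdot x$ attains its minimum in the interior, at a point of $P$. So $Dv(P)$ contains the ball of radius $\epsilon$.

On $P$ we have $g_\varphi=g+\p(D^2v)+O(\epsilon)\geq\p(D^2v)$ for a fixed small $\epsilon$. The concavity of $\det^{1/4n}$ gives $\det D^2v\leq\det\p(D^2v)\leq C\Lambda^4$ there. By the area formula $|P|\geq c>0$, and the integral bound now controls $\min\varphi$.
\end{proof}

\section{Proof of Theorem \ref{criterion}}
Let $(M,I,J,K,g)$ be compact hyperhermitian. Equation \eqref{flow} is parabolic, so it has a unique smooth solution on a maximal interval $[0,T)$. We write
$$
h=g_\varphi\,,\qquad \cL=\tfrac14\tr_h\nabla^2\,,\qquad \Box=\partial_t-\cL\,,\qquad \cF=\tfrac14\tr_hg\,,
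$$
and $|\alpha|^2=\frac14|\alpha|_h^2$ for $1$-forms. Then
\begin{equation}\label{basic}
\Box\varphi_t=0\,,\qquad \cL\varphi=n-\cF\,.
\end{equation}
The constants $C$ do not depend on time.

\begin{lem}\label{zero}
There is $C_0$ such that $|\varphi_t|+|\tilde\varphi_t|+|\tilde\varphi|\leq C_0$ and $\cF\geq 1/C_0$.
\end{lem}
\begin{proof}
The maximum principle gives $|\varphi_t|\leq\max|F|$. Hence $\Omega_\varphi^n/\Omega^n$ lies between positive constants. Lemma \ref{C0} then bounds $\tilde\varphi$, and the arithmetic-geometric mean inequality bounds $\cF$ from below.
\end{proof}

\begin{lem}\label{second}
If $(\mathrm S_r)$ holds for some $r>1$, then $C^{-1}g\leq h\leq Cg$ on $M\times[0,T)$.
\end{lem}
\begin{proof}
Fix $1<r'<\min(r,2)$ and set
$$
a=\frac1{r'}-\frac1r\,,\qquad \psi=\tilde\varphi+C_0+1\,,\qquad w=a\log\psi\,,\qquad \epsilon=\frac{a}{2(2C_0+1)}\,.
$$
Let $N$ be given by $(\mathrm S_r)$ for this $\epsilon$, and consider
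$$
Q(X,t)=\tfrac12\log h(X,X)-\log N(X)-w\,,\qquad X\in TM\setminus0\,.
$$
For $T'<T$, the maximum of $Q$ over $t\leq T'$ is attained at some $(X,t_1)$ with $X\in T_xM$ and $|X|_g=1$. It suffices to bound $h(X,X)$ there. Indeed, this bounds $Q$ and gives $h\leq Cg$ everywhere, and the lower bound on $\det h$ does the rest. So assume $t_1>0$ and $h(X,X)\geq1$.

Near $x$ put $\lambda=h(\tilde X,\tilde X)$, $\ell=\frac12\log\lambda$ and $\nu=\log N(\tilde X)$. All computations take place at $(x,t_1)$. Differentiating along geodesics we get $d\lambda=(\nabla h)(X,X)$ and $\nabla^2_{Y,Y}\lambda=(\nabla^2_{Y,Y}h)(X,X)$. Since $h=g+H$, formula \eqref{fourth} yields
$$
\cL\lambda=\frac1{16}\sum_L\tr_h\nabla^2_{LX,LX}h+O(\cF)\,.
$$
Differentiating $\varphi_t=\frac14\log\det(g^{-1}h)-F$ twice yields
$$
\lambda_t=\frac1{16}\sum_L\Big(\tr_h\nabla^2_{LX,LX}h-|\nabla_{LX}h|_h^2\Big)+O(1)\,.
$$
With $\alpha$ as in Lemma \ref{half}, we conclude that $\Box\lambda\leq-\frac{1}{2\lambda}|\alpha|^2+C\cF$. By \eqref{third}, $d\lambda-\alpha$ is bounded with respect to $g$, so $|\alpha|^2\geq(2-r')|d\lambda|^2-C\cF$. Therefore
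$$
\Box\ell=\frac{\Box\lambda}{2\lambda}+\frac{|d\lambda|^2}{2\lambda^2}\leq r'|d\ell|^2+\frac{C\cF}{\lambda}\,.
$$
Condition $(\mathrm S_r)$ implies $\p(\nabla^2\nu+r\,d\nu\otimes d\nu)\leq\epsilon g$. From this and \eqref{basic},
$$
-\Box\nu\leq\epsilon\cF-r|d\nu|^2\,,\qquad
-\Box w=\frac a\psi(n-\cF-\tilde\varphi_t)-\frac{|dw|^2}a\leq C-2\epsilon\cF-\frac{|dw|^2}a\,.
$$
At the maximum $d\ell=d\nu+dw$. Since $\frac1{r'}=\frac1r+a$, the Cauchy-Schwarz inequality gives $r'|d\ell|^2\leq r|d\nu|^2+\frac1a|dw|^2$. Adding up,
$$
0\leq\Box(\ell-\nu-w)\leq\Big(\frac C\lambda-\epsilon\Big)\cF+C\,.
$$
So either $\lambda\leq2C/\epsilon$ or $\cF\leq2C/\epsilon$. In the second case the eigenvalues of $h$ are bounded from below. Their product is bounded from above, so $\lambda$ is bounded again.
\end{proof}

\begin{lem}\label{converge}
If $C^{-1}g\leq h\leq Cg$ on $M\times[0,T)$, then the flow converges.
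\end{lem}
\begin{proof}
In a chart we have
$$
\log\det h=\min_A\big(\tr(A^{-1}h)+\log\det A-4n\big)\,,
$$
where $A$ ranges over a compact set of positive definite matrices containing the values of $h$. Substituting $h=g+\p(\nabla^2\varphi)$ turns \eqref{flow} into a uniformly parabolic Bellman equation
$$
\varphi_t=\min_A\big(a_A^{ij}(x)\partial_i\partial_j\varphi+b_A^i(x)\partial_i\varphi+f_A(x)\big)\,,
$$
whose coefficients are smooth uniformly in $A$. For such equations the Evans-Krylov theorem \cite{Krylov} bounds the interior parabolic $C^{2,\alpha}$ norm of a solution in terms of its oscillation. By Lemma \ref{zero} the oscillation is bounded on time intervals of length at most one. Schauder estimates then bound all derivatives of $\tilde\varphi$ uniformly in time, and so $T=\infty$.

We conclude as in \cite{Cao}. Apply the Krylov-Safonov Harnack inequality \cite{Krylov} on $[j,j+2]$ to $\max\varphi_t(\cdot,j)-\varphi_t$ and to $\varphi_t-\min\varphi_t(\cdot,j)$, which are non-negative and annihilated by $\Box$. Adding the two inequalities gives
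$$
\osc\varphi_t(\cdot,j+2)\leq(1-C^{-1})\osc\varphi_t(\cdot,j)\,.
$$
Since $\max\varphi_t$ and $\min\varphi_t$ are monotone, $\varphi_t$ tends to a constant $\log b$, and $\tilde\varphi_t\to0$ exponentially. So $\tilde\varphi$ converges uniformly, hence in $C^\infty$, and the limit solves \eqref{MA}.
\end{proof}

\begin{lem}\label{distal}
If $\nabla$ is distal, then $(\mathrm S_r)$ holds for every $r$.
\end{lem}
\begin{proof}
Choose splittings $E_i=E_{i-1}\oplus W_i$, and let $g_i$ be the metric on $W_i\cong E_i/E_{i-1}$. Then $\nabla=D+\Gamma$, where $D$ preserves each $(W_i,g_i)$ and $\Gamma_YE_i\subset E_{i-1}$. For $0<\delta<1$ let $N$ be the norm of the $D$-parallel metric $\sum\delta^{-2i}g_i$. The operator norms of $\Gamma$ and $D\Gamma$ with respect to $N$ are $O(\delta)$, the directions of differentiation being measured with $g$.

A $\nabla$-parallel field along a geodesic with velocity $Y$ satisfies $D_YX=-\Gamma_YX$ and $D_YD_YX=\Gamma_Y^2X-(D_Y\Gamma)_YX$. Hence $\nu=\log N(\tilde X)$ satisfies $|d\nu|_g+|\nabla^2\nu|_g\leq C\delta$ at $x$, and it remains to take $\delta$ small.
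\end{proof}

\begin{proof}[Proof of Theorem $\ref{criterion}$]
Convergence follows from Lemmas \ref{second} and \ref{converge}, and the distal case from Lemma \ref{distal}. A hyperk\"ahler metric is $\nabla$-parallel, so in that case $\nabla$ is distal.

On an HKT nilmanifold with Lie algebra $\mathfrak g$ one has $[LX,LY]=[X,Y]$ for all $X,Y\in\mathfrak g$ \cite{BDV}. So the terms $\mathfrak g_i$ of the upper central series are stable under $I,J,K$, and \eqref{obata} gives $\nabla_X\mathfrak g_i\subset\mathfrak g_{i-1}$. Thus $\nabla$ is distal.

A compact locally conformally hyperk\"ahler manifold which is not hyperk\"ahler is a quotient of a hyperk\"ahler cone by a homothety rescaling the radius $\varrho$. This is Verbitsky's structure theorem, see \cite[Section 2]{GV26}. If $g_C$ is the cone metric, $N(X)=|X|_{g_C}/\varrho$ descends to $M$. Moreover $\nabla g_C=0$ and $\p(\nabla^2\varrho^{-2})=\varrho^{-4}\big(8\p(d\varrho\otimes d\varrho)-2g_C\big)\leq0$. So $(\mathrm S_2)$ holds.
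\end{proof}

\section{Proof of Theorem \ref{eight}}
Let $M$ be as in Theorem \ref{eight}. By a theorem of Verbitsky \cite{V07}, a compact HKT manifold with holomorphically trivial canonical bundle has Obata holonomy in ${\rm SL}(n,\H)$. So there is a parallel $(4,0)$-form $\Theta$ which is a pointwise positive multiple of $\Omega^2$. Define a parallel metric on the rank $6$ bundle $V$ by
$$
\Phi(B)\wedge\Phi(B')=\langle B,B'\rangle\,\Theta\,.
$$
This pairing is also used in \cite{GLV}. If $B$ has quaternionic matrix $\left(\begin{smallmatrix}a&z\\ \bar z&c\end{smallmatrix}\right)$, then $\langle B,B\rangle$ is a positive multiple of $ac-|z|^2$. The signature is therefore $(1,5)$, and the semipositive forms fill the closed forward light cone. We record three consequences.
\begin{itemize}
\item If $B,B'\geq0$, then $\langle B,B'\rangle\geq0$. The inequality is strict if $B>0$ and $B'\neq0$.
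\item We have $\langle B,g\rangle=\frac18\langle g,g\rangle\tr_gB$.
\item The metric is negative definite on $g$-trace-free forms.
\end{itemize}

For $1$-forms $\alpha,\beta$, possibly with values in a bundle with connection, put
$$
\cD\alpha=\p(\Sym\nabla\alpha)\,,\qquad \alpha\cdot\beta=\p(\Sym\alpha\otimes\beta)\,.
$$
If $\alpha\ne0$ is real-valued, then $\alpha\cdot\alpha$ is semipositive and non-zero. We give $V\otimes V$ the product metric and write $\tr(B\otimes B')=\langle B,B'\rangle$. In Lemmas \ref{integrals} and \ref{parallel}, functions are integrated against $\Theta\wedge\bar\Theta$ unless another measure is shown.

\begin{lem}\label{integrals}
The following hold.
\begin{enumerate}
\item[(a)] There is a metric $g'$ conformal to $g$ with $\tr_{g'}\nabla\alpha=-d^*_{g'}\alpha$ for every $1$-form $\alpha$.
\item[(b)] If $\alpha$ is a real $1$-form and $d\alpha$ is $J$-invariant, then $\int_M\langle\cD\alpha,\cD\alpha\rangle=0$.
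\item[(c)] Every section $\xi$ of $V$ satisfies $\int_M\langle\cD\nabla\xi,\cD\nabla\xi\rangle=0$.
\item[(d)] Every section $\xi$ of $V$ satisfies $\int_M\tr\cD\nabla\xi=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $d\bar\Theta=0$, we have $\int_M\partial\tau\wedge\bar\Theta=0$ for every $(3,0)$-form $\tau$.

By \eqref{exact} and $\partial\Omega=0$, the form $\Phi(\nabla\alpha)\wedge\Omega$ is $\partial$-exact. Taking the real part of its integral gives $\int_M\langle g,g\rangle\tr_g\nabla\alpha=0$. Choose $g'={\rm e}^ug$ with ${\rm e}^{3u}dV_g=\langle g,g\rangle\Theta\wedge\bar\Theta$. Then $\int_M\tr_{g'}\nabla\alpha\,dV_{g'}=0$ for all $\alpha$. Multiplying $\alpha$ by test functions proves (a).

Now let $\alpha$ be as in (b), or let $\alpha=\nabla\xi$. In both cases the skew part of $\nabla\alpha$ is $J$-invariant. Hence $\sigma=-(J\alpha)^{1,0}$ satisfies $\partial^\nabla\sigma=\Phi(\cD\alpha)$, by \eqref{exact}. The curvature has type $(1,1)$, so $(\partial^\nabla)^2=0$ and
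$$
\langle\cD\alpha,\cD\alpha\rangle\,\Theta=\partial\langle\sigma\wedge\partial^\nabla\sigma\rangle\,.
$$
This proves (b) and (c). Finally, the wedge map $\pi\colon\Lambda^{j,0}\otimes V\to\Lambda^{j+2,0}$ satisfies $\pi\partial^\nabla=\partial\pi$, because $\nabla$ is torsion-free. Thus $(\tr\cD\nabla\xi)\,\Theta=\partial\pi(\sigma)$, which proves (d).
\end{proof}

By (a), $\Delta=\tr_{g'}\nabla^2$ is the usual connection Laplacian of $g'$. The next lemma belongs to the theory of harmonic metrics of Corlette and Donaldson \cite{Corlette,Donaldson}, extended to non-flat connections by Wu and Zhang \cite{WZ}. We prove the form that we need.

\begin{lem}\label{harmonic}
Either $V$ has a parallel null line subbundle, or it has a section $s>0$ such that $\langle s,s\rangle=1$ and $\Delta s$ is pointwise proportional to $s$.
\end{lem}
\begin{proof}
Here traces and integrals refer to $g'$. Fix a unit section $o>0$ and the Euclidean norm $\|v\|^2=2\langle v,o\rangle^2-\langle v,v\rangle$. For a unit section $s>0$ put $f=\langle s,o\rangle\geq1$ and $e=-\tr\langle\nabla s,\nabla s\rangle\geq0$. Write $s=fo+\sqrt{f^2-1}\,u$ with $u\perp o$ and $\|u\|=1$. A vector orthogonal to $s$ has the form $c(\sqrt{f^2-1}\,o+fu)+v$ with $v\perp o,u$. It follows that
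\begin{equation}\label{boost}
\|s\|\leq Cf\,,\qquad \|\nabla s\|+\|s\wedge\nabla s\|\leq Cf\sqrt e\,.
\end{equation}

Consider the harmonic map heat flow for unit sections,
$$
s_t=\Delta s-es\,,\qquad s(\cdot,0)=o\,.
$$
It is a semilinear parabolic system, and $\frac{d}{dt}\int e=2\int\langle s_t,s_t\rangle\leq0$. By \eqref{boost},
\begin{equation}\label{feq}
(\partial_t-\Delta)f=-ef-2\tr\langle\nabla s,\nabla o\rangle-\langle s,\Delta o\rangle\leq\big(C-\tfrac e2\big)f\,.
\end{equation}
As long as $f\leq m$, commuting derivatives in a $g'$-orthonormal frame gives
$$
(\partial_t-\Delta)e\leq-2e^2+2\sum_{i,j}\langle\nabla_is,\nabla_js\rangle^2+C_m(1+e)\leq C_m(1+e)\,.
$$
The maximum principle for $e+2(C_m+1)f$ then bounds $e$ in terms of $m$, and parabolic regularity bounds all higher derivatives. By \eqref{feq}, $f$ is bounded on finite time intervals, so the flow exists for all time. If $f$ is bounded on $M\times[0,\infty)$, then along a suitable sequence of times $s$ converges smoothly to a stationary solution, and we are done.

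Otherwise choose $t_j\to\infty$ such that $m_j=\max f(\cdot,t_j+1)$ is the maximum of $f$ on $M\times[0,t_j+1]$ and $m_j\to\infty$. Let $s_j,f_j,e_j$ be the values at time $t_j$. By \eqref{feq} and the boundedness of the heat kernel at time one, $m_j\leq C\int f_j$. Since $f_j\leq m_j$, we have $f_j\geq cm_j$ on a set of measure at least $c>0$. On the other hand, $|d\log f_j|\leq C(1+\sqrt{e_j})$ is bounded in $L^2$. The Poincar\'e inequality now shows that $1/f_j\to0$ in measure, hence in $L^2$.

The sections $\sigma_j=s_j/f_j$ are bounded in $L^\infty\cap W^{1,2}$. A subsequence converges, weakly in $W^{1,2}$ and strongly in $L^2$, to some $\sigma$ with $\langle\sigma,o\rangle=1$ and $\langle\sigma,\sigma\rangle=0$. By \eqref{boost}, $\|\sigma_j\wedge\nabla\sigma_j\|\leq C\sqrt{e_j}/f_j\to0$ in $L^1$, so $\sigma\wedge\nabla\sigma=0$. Contracting with $o$ gives $\nabla\sigma=-\langle\sigma,\nabla o\rangle\otimes\sigma$. Thus $\sigma$ is smooth and spans a parallel null line.
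\end{proof}

\begin{lem}\label{parallel}
The bundle $V$ has a non-zero parallel section $\eta\geq0$.
\end{lem}
\begin{proof}
We treat the two alternatives of Lemma \ref{harmonic} in turn.

\medskip\noindent{\em Case 1: there is a unit section $s>0$ with $\Delta s$ proportional to $s$.}
In a local orthonormal frame $w_i$ of the negative definite bundle $s^\perp$, write $\nabla s=\sum\theta^i\otimes w_i$. Differentiating $\langle s,s\rangle=1$ twice, we find
$$
\cD\nabla s=E\otimes s+\sum P^i\otimes w_i\,,\qquad E=\sum\theta^i\cdot\theta^i\geq0\,.
$$
The assumption on $\Delta s$ says that the $P^i$ are $g$-trace-free. By Lemma \ref{integrals}(c),
$$
0=\int_M\Big(\langle E,E\rangle-\sum\langle P^i,P^i\rangle\Big)\,.
$$
Here $\langle E,E\rangle\geq0$, and $\langle P^i,P^i\rangle<0$ unless $P^i=0$. So all the $P^i$ vanish. Now Lemma \ref{integrals}(d) reads $\int_M\langle E,s\rangle=0$. Hence $E=0$ and $s$ is parallel.

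\medskip\noindent{\em Case 2: there is a parallel null line.}
It is spanned by a global section $\eta\geq0$, and $\nabla\eta=\beta\otimes\eta$ for a real $1$-form $\beta$. After multiplying $\eta$ by a positive function we may assume $d^*_{g'}\beta=0$, so that $\cD\beta$ is trace-free. The form $d\beta$ is $J$-invariant, because $R\eta=d\beta\otimes\eta$. Lemma \ref{integrals}(b) therefore gives $\cD\beta=0$. So $\cD\nabla\eta=(\beta\cdot\beta)\otimes\eta$, and by Lemma \ref{integrals}(d)
\begin{equation}\label{betaeta}
\int_M\langle\beta\cdot\beta,\eta\rangle=0\,.
\end{equation}

Suppose that $\beta\not\equiv0$. Choose a null section $\xi\geq0$ with $\langle\xi,\eta\rangle=1$; a combination of $g$ and $\eta$ will do. The negative definite bundle $W=\eta^\perp/\R\eta$ inherits a metric connection $D$. Identify $W$ with $\{\xi,\eta\}^\perp$. Then there is a $W$-valued $1$-form $\gamma$ such that
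$$
\nabla\xi=-\beta\otimes\xi+\gamma\,,\qquad \nabla w=Dw-\langle\gamma,w\rangle\otimes\eta\quad\mbox{for }w\in\Gamma(W)\,.
$$
Write $\gamma=\sum\gamma^i\otimes w_i$ in a local orthonormal frame. Using $\cD\beta=0$ we obtain
$$
\cD\nabla\xi=(\beta\cdot\beta)\otimes\xi+E\otimes\eta+P\,,\qquad E=\sum\gamma^i\cdot\gamma^i\geq0\,,\qquad P=\cD\gamma-\beta\cdot\gamma\,,
$$
where $\cD\gamma$ is computed with $D$.

We now adjust $\xi$. Given a section $y$ of $W$, replace $\xi$ by the null section $\xi+y-\frac12\langle y,y\rangle\eta$. Then $\gamma$ becomes $\gamma+Dy+\beta\otimes y$, and $P$ becomes $P+\cD Dy-(\beta\cdot\beta)\otimes y$. So $\tr_{g'}P$ changes by
$$
-\big(D^*D+|\beta|^2_{g'}\big)y\,.
$$
This self-adjoint elliptic operator has no kernel, because $\beta\not\equiv0$, and so it is invertible. We may thus assume that all the components of $P=\sum P^i\otimes w_i$ are trace-free. By Lemma \ref{integrals}(c),
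$$
0=\int_M\Big(2\langle\beta\cdot\beta,E\rangle-\sum\langle P^i,P^i\rangle\Big)\,,
$$
and $P=0$ as in Case 1. Lemma \ref{integrals}(d) for $\xi$, added to \eqref{betaeta}, now gives
$$
0=\int_M\Big(\langle\beta\cdot\beta,\xi+\eta\rangle+\langle E,\eta\rangle\Big)\,.
$$
Both terms are non-negative and $\xi+\eta>0$. This forces $\beta\equiv0$, against our supposition. Hence $\eta$ is parallel.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{eight}$]
Let $\eta$ be given by Lemma \ref{parallel}. If $\eta>0$, it is a parallel metric on $TM$. Otherwise $E_1=\ker\eta$ is a parallel quaternionic line subbundle, and $\eta$ is a parallel metric on $TM/E_1$. Since $\Theta\wedge\bar\Theta$ is parallel, $E_1$ has a parallel volume form. A quaternionic line carries exactly one hyperhermitian metric of given volume, so $E_1$ has a parallel metric too. In both cases $\nabla$ is distal, and Theorem \ref{criterion} applies.
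\end{proof}

\section{Proof of Theorem \ref{counter}}
Put $m=n-1$ and $M=M_{n,k}$, with $I,J,K$ acting on $\H^n$ by left multiplication. The dilations $A_\tau(q,y)=(\tau q,\tau^ky)$, $\tau>0$, and the right action of ${\rm Sp}(m)$ on $y$ generate a group $G$ of automorphisms of $M$. Define $u_0\in C^\infty(\H^n\setminus\{0\})$ implicitly by
$$
|q|^2{\rm e}^{-2u_0}+|y|^2{\rm e}^{-2ku_0}=1\,.
$$
It is ${\rm Sp}(m)$-invariant and satisfies
\begin{equation}\label{u0}
u_0\circ A_\tau=u_0+\log\tau\,,\quad u_0(q,0)=\log|q|\,,\quad u_0\geq\max\big(\log|q|,\tfrac1k\log|y|\big)\,.
\end{equation}

\begin{lem}\label{hopf}
The tensor $g=\p(\nabla^2u_0)$ is a $G$-invariant HKT metric on $M$, and $M$ satisfies $(\mathrm S_{2/k})$.
\end{lem}
\begin{proof}
Write $(y_1,y_2)=(q,y)$, $(k_1,k_2)=(1,k)$ and $a_j=|y_j|^2{\rm e}^{-2k_ju_0}$. Fix a point $x$ with $y_1,y_2\neq0$ and a vector $X=(X_1,X_2)$. For a function $v$, let $v'$ and $\Delta v$ be the gradient and the Laplacian at $z=0$ of $\H\ni z\mapsto v(x+zX)$. A direct computation gives
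$$
\Delta\log|y_j|^2\geq4|X_j|^2/|y_j|^2\geq\big|(\log|y_j|^2)'\big|^2\,.
$$
Let $Z_j=(\log a_j)'$ and $\bar k=\sum k_ja_j$. Differentiating $a_1+a_2=1$ we get $\sum a_jZ_j=0$ and $\sum a_j\Delta\log a_j\leq0$. Hence
$$
2\bar k\,\Delta u_0\geq\sum a_j\Delta\log|y_j|^2\geq4\sum{\rm e}^{-2k_ju_0}|X_j|^2\geq\sum\frac{a_j}{k_j}|Z_j+2k_ju_0'|^2\geq4\bar k\,|u_0'|^2\,.
$$
The resulting bounds $\bar k\Delta u_0\geq2\sum{\rm e}^{-2k_ju_0}|X_j|^2$ and $\Delta u_0\geq2|u_0'|^2$ extend by continuity to all $x\neq 0$.

The first bound shows that $g>0$. By \eqref{u0} it is a $G$-invariant metric on $M$, and it is HKT since $\Omega=\partial\partial_Ju_0$. The second bound shows that $\p(\nabla^2{\rm e}^{-cu_0})\leq0$ for $0\leq c\leq2$. For $r=2/k$, the function defined by
$$
N(X)^r={\rm e}^{-ru_0}|X_1|^r+{\rm e}^{-2u_0}|X_2|^r
$$
descends to $TM$. The fields $\tilde X$ are constant, so $N$ satisfies $(\mathrm S_r)$.
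\end{proof}

From now on assume $k>2+\frac1m$. We can then fix $0<\beta<2<\gamma<\gamma'<3$, all close to $2$, such that
\begin{equation}\label{exponents}
\gamma'\Big(1+m+\frac{2m}\beta\Big)<2km\,.
\end{equation}
Let $\vartheta\in[0,\pi]$ be the angle between $q\neq0$ and the positive real axis. Fix $\vartheta_1\in(\frac\pi{\gamma-1},\pi)$, and let $S\subset M$ be the image of the cone $\{q\neq0,\ \vartheta\leq\vartheta_1\}$.

\begin{lem}\label{barrier}
For every $\Lambda$ there is $c(\Lambda)>0$ with the following property. If $\varphi\in C^2(M)$ is $G$-invariant, $\Omega_\varphi>0$ and $\osc\varphi\leq\Lambda$, then $\Omega_\varphi^n\geq c(\Lambda)\,\Omega^n$ at some point of $S$.
\end{lem}
\begin{proof}
Let $u=u_0+\varphi$ on $\H^n\setminus\{0\}$, so that $g_\varphi=\p(\nabla^2u)$. For $q\neq0$ put
$$
U(q,y)=u(q,y)-u(q,0)\,.
$$
This function is $G$-invariant. Since $u(q,\cdot)$ is radial and subharmonic, and by \eqref{u0},
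\begin{equation}\label{U}
U\geq0\,,\qquad U\geq\tfrac1k\log|y|-\log|q|-\Lambda\,.
\end{equation}

\medskip\noindent{\em The barrier.}
The function
$$
w(q)=|q|^{-\gamma}\,\frac{\sin((\gamma-1)\vartheta)}{\sin\vartheta}
$$
is smooth and harmonic on $\{\vartheta<\pi\}\subset\R^4\setminus\{0\}$, and it is negative where $\vartheta=\vartheta_1$. Fix $\kappa>0$ so small that $W=w+\kappa|q|^{-\gamma'}$ is negative on $\{|q|\geq1,\ \vartheta=\vartheta_1\}$. On the region
$$
\mathcal R=\{|q|\geq1,\ \vartheta\leq\vartheta_1,\ y\neq0\}
$$
we have $W\leq W_0|q|^{-\gamma}$ for a constant $W_0>0$. Set
$$
f(q,y)=W(q)-B|y|^{-\beta}\,,
$$
where $B$ is chosen so that $\frac1{k\beta}\log(B/W_0)=\Lambda+W_0$.

\medskip\noindent{\em The function $f-U$ has a positive interior maximum in $\mathcal R$.}
Where $\vartheta=\vartheta_1$ we have $f<0\leq U$. Where $f>0$ we have $|y|^\beta>B/W_0$; if moreover $|q|=1$, then \eqref{U} gives $U\geq W_0\geq f$. So $f\leq U$ on both faces of $\mathcal R$.

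For $\epsilon>0$ the set $\{f-U\geq\epsilon\}\subset\mathcal R$ is compact. Indeed, on it $W\geq\epsilon$ bounds $|q|$, the inequality $f>0$ bounds $|y|$ from below, and $U\leq W_0$ bounds $|y|$ from above.

It remains to find a point where $f>U$. Take $q=t$ real and large, and $|y|=(2Bt^\gamma)^{1/\beta}$. Then $f\geq\frac12t^{-\gamma}$. The function $U(1,\cdot)$ is $C^2$, even, and zero at the origin. Hence, for a constant $C_\varphi$ depending on $\varphi$,
$$
U(t,y)=U(1,t^{-k}y)\leq C_\varphi\,t^{2\gamma/\beta-2k}=o(t^{-\gamma})\,,
$$
because \eqref{exponents} implies $\gamma+2\gamma/\beta<2k$.

\medskip\noindent{\em The estimate at the maximum point.}
Below, $c$ denotes positive constants depending on $\Lambda$ but not on $\varphi$. Since $U$ is invariant, $\frac{d}{d\tau}\big|_{\tau=1}f\circ A_\tau=0$ at the maximum point. There $W>0$, so
\begin{equation}\label{euler}
k\beta B|y|^{-\beta}=\gamma W+(\gamma'-\gamma)\kappa|q|^{-\gamma'}\geq c\,|q|^{-\gamma'}\,.
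\end{equation}
Moreover $\nabla^2U\geq\nabla^2f$, and $q\mapsto u(q,0)$ is subharmonic. Therefore
$$
\p(\nabla^2u)\geq\p(\nabla^2f)\geq\frac{\kappa\gamma'(\gamma'-2)}4|q|^{-\gamma'-2}|dq|^2+\frac{B\beta(2-\beta)}4|y|^{-\beta-2}|dy|^2\,.
$$
Write $\MA(u)=(\det\p(\nabla^2u))^{1/4}$ in the standard coordinates. By \eqref{euler}, \eqref{exponents} and $|q|\geq1$,
$$
\MA(u)\geq c\,|q|^{-\gamma'-2}|y|^{-m(\beta+2)}\geq c\,|q|^{-2-\gamma'(1+m+2m/\beta)}\geq c\,|q|^{-2-2km}\,.
$$
On the other hand, $A_\tau^*g=g$ implies that ${\rm e}^{(2+2km)u_0}\MA(u_0)$ descends to $M$, and so it is bounded. By \eqref{u0}, $\MA(u_0)\leq C|q|^{-2-2km}$. Thus $\Omega_\varphi^n/\Omega^n=\MA(u)/\MA(u_0)\geq c$ at the maximum point.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{counter}$]
Part (1) follows from Lemma \ref{hopf} and Theorem \ref{criterion}.

For part (2), take a smooth $G$-invariant function $0\leq\chi\leq1$ which vanishes on $S$ and equals $1$ on a non-empty open set $O$. A cut-off in the variables $\cos\vartheta$ and $|y|^2/|q|^{2k}$, supported near the negative real $q$-axis, has these properties. For $0<\delta<1$ let
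$$
F=\log(\chi+\delta)\,.
$$

Choose $\psi\in C^\infty(M)$ with $\tr_g\nabla^2\psi<-4n$ outside $O$. To obtain it, solve a linear Dirichlet problem outside a small ball in $O$ and extend the solution smoothly. If $\Omega_\varphi>0$, then at a maximum point of $\varphi-\psi$ we have $0<g_\varphi\leq g+\p(\nabla^2\psi)$. Such a point lies in $O$, where $F\geq0$. Consequently
\begin{equation}\label{touch}
\log\frac{\Omega_\varphi^n}{\Omega^n}-F\leq C_1\qquad\mbox{at every maximum point of }\varphi-\psi\,,
\end{equation}
with $C_1$ independent of $\varphi$ and $\delta$.

Suppose that $(\varphi,b)$ is a $C^2$ solution of \eqref{MA}. By \eqref{touch}, $b\leq{\rm e}^{C_1}$. By the strong maximum principle, each translate of $\varphi$ under $G$ differs from $\varphi$ by a constant. The constant is zero, since the two functions have the same maximum. So $\varphi$ is $G$-invariant.

Suppose instead that $\varphi$ is a smooth solution of \eqref{flow} on $[0,t_0]$. It is $G$-invariant by uniqueness, and \eqref{touch} gives $\varphi\leq\osc\psi+C_1t$. As for the K\"ahler-Ricci flow \cite{TZ}, formula \eqref{basic} gives $\Box(t\varphi_t-\varphi-nt)=-\cF<0$. Hence $t\varphi_t\leq\varphi+nt$, and $\varphi_t(\cdot,t_0)\leq n+C_1+t_0^{-1}\osc\psi$.

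In either case we obtain a $G$-invariant $\varphi\in C^2(M)$ such that
$$
\Omega_\varphi>0\,,\qquad \Omega_\varphi^n\leq C_2(\chi+\delta)\,\Omega^n\,,
$$
with $C_2$ independent of $\delta$. Lemma \ref{C0} gives $\osc\varphi\leq\Lambda$, again independently of $\delta$. Since $\chi=0$ on $S$, Lemma \ref{barrier} yields $c(\Lambda)\leq C_2\delta$. For small $\delta$ this is false, so neither solution exists.
\end{proof}

\section{Further developments}
By Theorem \ref{criterion}, the Alesker-Verbitsky conjecture would follow in every dimension if the Obata connection of a compact HKT manifold with trivial canonical bundle were always distal. We know of no example where this fails. The proof of Lemma \ref{parallel} relies on the Lorentzian metric of $V$, which is special to $n=2$.

Two borderline questions also remain open: whether $(\mathrm S_1)$ implies convergence, and whether \eqref{MA} is always solvable on $M_{n,k}$ for $2\leq k\leq2+\frac1{n-1}$.

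\end{document}
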